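\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sh}{\one_{\rm sh}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
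\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Landau damping and the phonon Boltzmann equation]{Landau damping and the phonon Boltzmann equation for interacting bosons at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Bose--Hubbard model in its Gibbs state at a fixed positive temperature. We pass first to infinite volume and then to the mean-field limit, in which the density $\rho$ tends to infinity and the on-site repulsion equals $g/\rho$. For $g\geq3/2$ we prove that on the time scale $\rho$ the Bogoliubov quasiparticles decay exponentially, at the sum of the Beliaev and Landau rates, and that the fluctuations of their distribution obey the linearized Peierls--Boltzmann equation. Both statements hold for all kinetic times. The proof uses the extended space of Derezi\'nski and Napi\'orkowski \cite{DN} at every site of the lattice.
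\end{abstract}
\maketitle

\section{Introduction and main results}

Bogoliubov's theory replaces a weakly interacting Bose gas by an ideal gas of quasiparticles, which we will call \emph{phonons}. An ideal gas does not relax. Relaxation is attributed to the cubic terms left out by this theory. They allow a phonon to split in two (\emph{Beliaev damping} \cite{Be}) or to merge with a thermal phonon (\emph{Landau damping} \cite{HM}). The same processes make up the collision operator of the \emph{phonon Boltzmann equation} of Peierls (\cite{Pe}, see also \cite{KD,Sp}). All these predictions rest on the Fermi golden rule. Our aim is to derive them from the many-body dynamics, for lattice bosons in thermal equilibrium.

Let $\Lambda=(\zz/L\zz)^3$, let $a_x^*,a_x$ be bosonic creation and annihilation operators, and $n_x=a_x^*a_x$. We consider the Bose--Hubbard Hamiltonian
\begin{equation}\label{ham}
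H=\sum_{\langle xy\rangle}\big(n_x+n_y-a_x^*a_y-a_y^*a_x\big)+\frac{g}{2\rho}\sum_x(n_x-\rho)^2 ,
\end{equation}
where the first sum runs over nearest neighbor bonds. The Gibbs state and the dynamics are
\[
\langle X\rangle=Z^{-1}\Tr X\e^{-\beta H},\qquad X(t)=\e^{\ii tH}X\e^{-\ii tH}.
\]
The constants $g,\beta>0$ are fixed. We write
\[
\Lim X_{\rho,L}=X\qquad\text{for}\qquad\lim_{\rho\to\infty}\limsup_{L\to\infty}|X_{\rho,L}-X|=0 .
\]

For $p\in\T^3=(\rr/2\pi\zz)^3$ set
\[
\varepsilon_p=\sum_{j=1}^3(2-2\cos p_j),\quad e_p=\sqrt{\varepsilon_p(\varepsilon_p+2g)},\quad S_p=\frac{\varepsilon_p}{e_p},\quad N_p=\frac1{\e^{\beta e_p}-1}.
\]
All integrals over momenta include the factor $(2\pi)^{-3}$.

We define phonons in terms of the density and the phase. At each site we embed $l^2(\{0,1,\dots\})$ in $l^2(\zz)$. On the resulting \emph{extended space} the operator $U_x=\e^{\ii\theta_x}$ that lowers $n_x$ by one is unitary. With $a_x=U_x\sqrt{\max(n_x,0)}$, formula \eqref{ham} defines an operator on the extended space that preserves the physical one. The Gibbs state remains supported on the physical space. Fix an odd $2\pi$-periodic function $\mathfrak f$ of Gevrey class $2$ with $\mathfrak f(s)=s$ for $|s|\leq1$. Let $\nabla_j$ be the forward difference, $\lambda=\rho^{-1/2}$, and
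\begin{equation}\label{fields}
\nu_x=\lambda\big(n_x+\tfrac12-\rho\big),\qquad u_{x,j}=\lambda^{-1}\mathfrak f(\nabla_j\theta_x).
\end{equation}
For $p\neq0$ in the dual lattice the \emph{phonon creation operator} is
\begin{equation}\label{phon}
b_p^*=\frac{1}{\sqrt{e_pL^3}}\sum_x\e^{\ii px}\Big(\frac{\sqrt{\varepsilon_p+2g}}2\,\nu_x-\frac{\ii}{\sqrt{\varepsilon_p}}(\nabla^*u)_x\Big).
\end{equation}
To leading order this is the usual Bogoliubov transformation.

The amplitude of the process $p\to q,r$, where $p=q+r$, is $\lambda M(q,r)$ with
\begin{multline*}
M(q,r)=\frac{\sqrt{S_pS_qS_r}}4\Big(\frac{\varepsilon_p-\varepsilon_q-\varepsilon_r}{S_qS_r}+\frac{\varepsilon_p+\varepsilon_r-\varepsilon_q}{S_pS_r}\\+\frac{\varepsilon_p+\varepsilon_q-\varepsilon_r}{S_pS_q}-\varepsilon_p-\varepsilon_q-\varepsilon_r\Big).
\end{multline*}
The golden rule predicts the damping rate
\begin{equation}\label{gamma}
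\begin{split}
\gamma_p={}&\frac\pi2\int M(q,p-q)^2(1+N_q+N_{p-q})\,\delta(e_p-e_q-e_{p-q})\,\dd q\\
&+\pi\int M(p,q)^2(N_q-N_{p+q})\,\delta(e_{p+q}-e_p-e_q)\,\dd q .
\end{split}
\end{equation}
The first line is the Beliaev term and the second is the Landau term. We will see that $\gamma$ is bounded and continuous.

The \emph{linearized collision operator} $\cC$ acts on $L^2(\T^3,N_p(1+N_p)\dd p)$ and is given by
\begin{multline}\label{coll}
(f|\cC f)=\pi\iint M(q,r)^2N_{q+r}(1+N_q)(1+N_r)\\\times|f(q+r)-f(q)-f(r)|^2\,\delta(e_{q+r}-e_q-e_r)\,\dd q\,\dd r .
\end{multline}
It satisfies $0\leq\cC\leq6\sup\gamma$. To observe the phonon distribution on the scale of the mean free path, we take $f\in C_{\rm c}^\infty(\rr^3\times(\T^3\setminus\{0\}))$ and set
\begin{gather*}
W(f)=\frac{\rho^{3/2}}{L^3}\sum_{p,q}f\big(\rho(p-q),q\big)\big(b_p^*b_q-\langle b_p^*b_q\rangle\big),\\
(f'|f)=\iint\overline{f'(\xi,q)}f(\xi,q)N_q(1+N_q)\,\dd\xi\,\dd q .
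\end{gather*}
Here $p-q$ is taken in $]-\pi,\pi]^3$, and $\xi$ is dual to the macroscopic position $x/\rho$.

Our main result has two parts.

\begin{thm}\label{main}
Let $\beta>0$ and $g\geq3/2$.
\begin{enumerate}
\item There is a real function $\tilde e$, bounded and continuous on $\T^3\setminus\{0\}$, such that for all $F\in C_{\rm c}^\infty(\T^3\setminus\{0\})$ and $t\geq0$
\[
\Lim\frac1{L^3}\sum_pF(p)\,\e^{-\ii\rho te_p}\langle b_p\,b_p^*(\rho t)\rangle=\int F(p)(1+N_p)\,\e^{\ii t\tilde e_p-t\gamma_p}\,\dd p .
\]
\item For all test functions $f,f'$ as above and $t\geq0$
\[
\Lim\big\langle W(f')^*\,W(f)(\rho t)\big\rangle=\big(f'\big|\e^{t(\ii\xi\cdot\nabla e-\cC)}f\big).
\]
\end{enumerate}
\end{thm}

Part (1) has a consequence that involves only the particle density. Let $\nu_p=L^{-3/2}\sum_x\e^{\ii px}\nu_x$. The \emph{dynamic structure factor} is defined by $\langle\nu_p^*\nu_p(t)\rangle=\int\e^{\ii t\omega}\mathcal S(p,\dd\omega)$. Its Bogoliubov peak is a Lorentzian of width $\gamma_p/\rho$:

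\begin{cor}\label{coro}
Let $F$ be as above and $G\in C_{\rm c}(\rr)$. Then
\begin{multline*}
\Lim\frac1{L^3}\sum_pF(p)\int G\big(\rho(\omega-e_p)\big)\mathcal S(p,\dd\omega)\\
=\int F(p)S_p(1+N_p)\int\frac{G(s)\,\gamma_p\,\dd s}{\pi\big((s-\tilde e_p)^2+\gamma_p^2\big)}\,\dd p ,
\end{multline*}
where the inner integral on the right means $G(\tilde e_p)$ if $\gamma_p=0$.
\end{cor}

\begin{remark}
\begin{enumerate}
\item If $g<18$, then $e_p$ is strictly convex along the diagonal near $0$. Small momenta near the diagonal can then split into almost parallel ones, for which $M\simeq\frac32(2g)^{1/4}(|p||q||r|)^{1/2}$. Hence both terms of \eqref{gamma} are nontrivial. For larger $g$ the damping is predicted to disappear \cite{TG}.
\item The condition $g\geq3/2$ is used once, in the Appendix, to exclude a curve of singular points on a resonant surface. We treat neither smaller $g$ nor the gas in the continuum.
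\end{enumerate}
\end{remark}

For the condensed Bose gas the damping rates have been studied mathematically by Derezi\'nski, Li and Napi\'orkowski \cite{DLN} at zero temperature and by Derezi\'nski and Pettinari \cite{DP1} at positive temperature; see also \cite{DP2}. These papers use perturbation theory for effective Hamiltonians and do not control the many-body dynamics. Chen and Hott \cite{CH} start from the many-body dynamics and find the three-phonon collision term as a small correction, for times much shorter than the kinetic one.

Closest to Theorem \ref{main} is the work of Lukkarinen and Spohn \cite{LS}. They prove the decay of equilibrium time correlations for the classical lattice Schr\"odinger equation, in dimension at least $4$, for short kinetic times, and in a state with summable cumulants. For weakly interacting fermions see \cite{MNST}, and for wave kinetic equations away from equilibrium see \cite{DH,ST}. We know of no earlier derivation of Landau damping or of the linearized phonon Boltzmann equation from the dynamics of interacting bosons. The new difficulties are that the phonons are gapless, that summability of the cumulants is not available, and that vortices have to be excluded.

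Our starting point is the method of \cite{DN}. There the extended space is introduced for the zero mode, in order to carry Seiringer's theorem on the excitation spectrum \cite{S} over to large volumes. Admitting negative occupation numbers makes $U$ unitary, and one can then compute with canonical commutation relations and estimate the nonphysical part afterwards. We do this at every site. The Hamiltonian becomes a function of the fields \eqref{fields}, in which the phase appears only through its gradient. As a result, each order of perturbation theory loses only logarithms of an infrared cutoff.

In Sections \ref{s:large}--\ref{s:eff} we use this to represent the dynamics of observables on a Fock space, up to degree of order $\log\log\rho$. In Sections \ref{s:res} and \ref{s:kin} we solve the resolvent equation on that space approximately. Such a small degree suffices because we add a damping that grows doubly exponentially with the degree.

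Several other ingredients are borrowed. We use the $c$-number substitution in the form of \cite{LSY}, Wick polynomials of a non-Gaussian state as in \cite{LM}, and estimates of the type of Kato smoothing \cite{Ka}. Renormalized propagators, and the shortening of the time span of long collision histories, are familiar from \cite{EY,ESY}. A triangular ansatz for a resolvent equation on a Fock space was used for the stochastic Burgers equation in \cite{CGT}.

\section{Miscellanea}

From now on $\rho$ is large and $\fn=\log\log\rho$. The letters $C,c$ denote positive constants independent of $\rho$ and $L$. The letter $K$ denotes any quantity bounded by $\exp(\fn^C)$. Thus $K=\rho^{o(1)}$, and $\log\rho$, $n!$ and $K^n$ with $n\leq\fn^C$ are all of this type. We fix an even cutoff $\chi$ of Gevrey class $2$, nonincreasing on $[0,\infty[$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. We write $\varepsilon=\nabla^*\nabla$, and $e$ for the Fourier multiplier $e_p$.

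The square root $\Omega$ of the Gibbs density matrix is a unit vector in the space of Hilbert--Schmidt operators. The \emph{Liouvillean} $\cL=[H,\cdot]$ is self-adjoint on this space and $\cL\Omega=0$. Let $m(s)=\frac s2\coth\frac{\beta s}2$, and let $(\cdot,\cdot)_{\rm D}$ be the Duhamel two-point function \cite{DLS}. For operators on the physical space, expansion in an eigenbasis of $H$ gives
\begin{gather}
\beta\langle X^*\cL X\rangle\geq\langle X^*X\rangle-\langle XX^*\rangle,\label{eeb}\\
\tfrac12\langle F\,\cL X+(\cL X)F\rangle=\langle[F,m(\cL)X]\rangle,\label{kms}\\
\langle X^2\rangle\leq(X,X)_{\rm D}+\tfrac\beta{12}\langle[X,\cL X]\rangle\qquad(X=X^*).\label{duh}
\end{gather}

Let $B\subset\Lambda$, and let $|z\rangle$, $z\in\mathbb C^B$, be the coherent states, with $\int|z\rangle\langle z|\dd z=\one$. A Hamiltonian $H'$ has the lower symbol $H'_{\rm low}(z)=\langle z|H'|z\rangle$ and the upper symbol defined by $H'=\int|z\rangle\langle z|\otimes H'_{\rm up}(z)\dd z$. Both act on the modes outside $B$. The Peierls--Bogoliubov and Berezin--Lieb inequalities (see \cite{LSY}) state that for every $z'$
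\begin{equation}\label{bl}
\Tr\e^{-\beta H'_{\rm low}(z')}\leq\Tr\e^{-\beta H'}\leq\int\Tr\e^{-\beta H'_{\rm up}(z)}\dd z .
\end{equation}

We regard $\T^3$ as an algebraic set, with the chordal distance. Then $e_p$ and its derivatives are semialgebraic. We need two standard facts \cite{BCR,YC}.
\begin{itemize}
\item[(A1)] The members of a semialgebraic family have a bounded number of connected components. If they are subsets of $\T^3$ of dimension at most $2$, then their area in a cube of side $R$ is $O(R^2)$, and their $R$-neighborhoods have volume $O(R)$.
\item[(A2)] A positive semialgebraic function of $R\in\,]0,1]$ is at least $R^C$ for small $R$.
\end{itemize}

\section{Bounds on large fluctuations}\label{s:large}

In this section all operators act on the physical space. For neighbors $x,y$ let $n_{xy}=\frac12(a_x-a_y)^*(a_x-a_y)$. This is the number operator of one mode.

\begin{thm}\label{tails}
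Let $O=|n_x-\rho|$ or $O=n_{xy}$, and $L\geq C\log\rho$. Then
$\langle\one(O\geq\rho^{3/4})\rangle\leq\exp(-\rho^{1/5})$.
\end{thm}

\begin{lemma}\label{moments}
For $k\leq\rho^{1/2}$ we have $\langle n_x^k\rangle\leq(C\rho)^k$.
\end{lemma}
\begin{proof}
We apply \eqref{eeb} to $X=a_x^k$, for which
\[
\cL X=ka_x^{k-1}\sum_{y\sim x}a_y-ka_x^k\Big(6+\frac g\rho\big(n_x-\rho-\tfrac k2\big)\Big).
\]
The Schwarz and H\"older inequalities and translation invariance give $|\langle a_x^{*k}a_x^{k-1}a_y\rangle|\leq\langle n_x^k\rangle$. Hence $\langle n_x(n_x-1)\cdots(n_x-k)\rangle\leq C\rho\langle(n_x+k)^k\rangle$. Treating $n_x\leq2\rho$ separately, we get $\langle n_x^{k+1}\rangle\leq C\rho\langle n_x^k\rangle+(C\rho)^{k+1}$, which we iterate.
\end{proof}

Let $B_k$ be the cube $\{x':|x'-x|_\infty\leq k\}$. Choose $R=O(\log\rho)$ with $(1+g/4)^{R-2}\geq\rho$. Set $B=B_R$, $n_B=\sum_{x'\in B}n_{x'}$ and
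\[
H^{\rm loc}=n_{xy}+\frac g{4\rho}(n_x-\rho)^2 .
\]
This is one half of a bond term plus one half of a site term of $H$.

\begin{lemma}\label{free}
There is $C_0$ such that $\Tr\e^{-\beta(H-H^{\rm loc}+C_0n_B/\rho)}\leq(C\rho)^{|B|}Z$.
\end{lemma}
\begin{proof}
Let $H(z)$ and $H^{\rm loc}(z)$ be obtained by substituting $z_{x'}$ for $a_{x'}$ and $|z_{x'}|^2$ for $n_{x'}$, $x'\in B$. They differ from the upper and lower symbols by at most $C(|B|+\|z\|^2/\rho)$. Put $r_{x'}=|z_{x'}|$. Expanding in the hopping terms, we see that $\Tr\e^{-\beta(H-H^{\rm loc})(z)}$ does not decrease when $z$ is replaced by $r$.

We claim that there is $r'$ with $\|r'\|^2\leq\|r\|^2+\rho|B|$ and
\begin{equation}\label{hole}
H(r')\leq H(r)-H^{\rm loc}(r)+|B|+\|r\|^2/\rho .
\end{equation}
This follows by hole filling. Let $E_k$ be the sum of the site and bond terms of $H(r)$ inside $B_k$. Let $X_k$ be the sum of $(r_{x'}-\sqrt\rho)^2$ over $B_{k+1}\setminus B_k$. Then $H^{\rm loc}(r)\leq E_1/2$ and $E_{k+1}-E_k\geq gX_k/2$. Suppose that $X_k\leq E_k/2$ for some $1\leq k<R$. Replacing $r$ by $\sqrt\rho$ on $B_k$ then lowers $H(r)$ by a number that is at least $E_k-X_k\geq H^{\rm loc}(r)$. Otherwise $E_{k+1}\geq(1+g/4)E_k$ for all these $k$. Then $H^{\rm loc}(r)\leq X_{R-1}/\rho$, and $r'=r$ will do.

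By \eqref{hole} and both inequalities in \eqref{bl}, for large $C_0$ the trace in the lemma is at most $Z\e^{C|B|}\int\e^{-\|z\|^2/\rho}\dd z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tails}]
Let $A=\exp\big(\frac\lambda2\min(O-\rho^{3/4},0)\big)$. Suppose that $\langle A^2\rangle>\exp(-\rho^{1/5})$, and consider the state $\varsigma=A\Omega^2A/\langle A^2\rangle$. In this state $O\geq\rho^{3/4}/2$ with probability at least $1/2$. Hence $\varsigma(H^{\rm loc})\geq c\rho^{1/2}$.

Since $A$ commutes with $n_B$, H\"older's inequality and Lemma \ref{moments} give $\varsigma(n_B^2)\leq C\rho^2|B|^2$. The operator $\varsigma$ has the same eigenvalues as $\Omega A^2\Omega/\langle A^2\rangle\leq\Omega^2/\langle A^2\rangle$. By the operator monotonicity of the logarithm, the relative entropy obeys
\[
S(\varsigma|\Omega^2)\leq\rho^{1/5}+\frac{\beta\langle[A,[H,A]]\rangle}{2\langle A^2\rangle}.
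\]
Now $\log A$ is a $\lambda$-Lipschitz function of the occupation number of one mode. The terms of $H$ that do not commute with $A$ change this number by at most $2$, commute with $n_B$, and are bounded by $C(\rho+n_B^2/\rho)$. So the last fraction is at most $C\varsigma(1+n_B^2/\rho^2)\leq K$. The Gibbs variational principle and Lemma \ref{free} now yield
\[
\beta\varsigma(H^{\rm loc})\leq S(\varsigma|\Omega^2)+\beta C_0\varsigma(n_B)/\rho+|B|\log(C\rho)\leq2\rho^{1/5}.
\]
This is a contradiction. It remains to note that $\one(O\geq\rho^{3/4})\leq A^2$.
\end{proof}

\section{Extended space}

We first turn Theorem \ref{tails} into a statement about the phases. Angles are taken in $]-\pi,\pi]$.

\begin{lemma}\label{phase}
For neighbors $x,y$ we have $\langle\one(|\theta_x-\theta_y|\geq C\rho^{-1/8})\rangle\leq\exp(-\rho^{1/6})$.
\end{lemma}
\begin{proof}
We use coherent states on $\{x,y\}$ and the probability measure $\|\langle z|\Omega\|^2\dd z$. For a mode with $n$ particles, $|z|^2$ has the Gamma distribution with parameter $n+1$. So by Theorem \ref{tails}, outside a set of probability $C\exp(-\rho^{1/5})$,
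\[
|z_x|^2,\ |z_y|^2=\rho+O(\rho^{3/4}),\qquad|z_x-z_y|=O(\rho^{3/8}).
\]
In $\Omega=\int|z\rangle\langle z|\Omega\,\dd z$ the exceptional set contributes a vector whose squared norm is at most its probability. The remaining set has polynomial volume.

It is therefore enough to localize the phase of one coherent state with $|z|^2=\rho+O(\rho^{3/4})$. Its wave function is $\sum_{n\geq0}w(n)\e^{\ii n(\arg z-\theta)}$, where $w(n)=\e^{-|z|^2/2}|z|^n\Gamma(n+1)^{-1/2}$. By Stirling's formula, $w$ is analytic and bounded for $|\Re n-\rho|\leq\rho/2$, $|\Im n|\leq\sqrt\rho$. Moreover, the integers with $|n-\rho|\geq\rho/4$ contribute $O(\e^{-c\rho})$. We sum by parts $k=\lfloor\rho^{1/4}\rfloor$ times and use Cauchy's estimate. For $|\theta-\arg z|\geq\rho^{-1/8}$ this bounds the wave function by $C\rho(C\rho^{-1/8})^k$.
\end{proof}

Let $\varphi_i$, $i\in\zz^3\times\{0,1,2,3\}$, be commuting variables standing for $\nu_x$ and $u_{x,j}$. We consider polynomials in $\varphi$ with summable coefficients, and denote their $l^1$ norm by $\|\cdot\|_1$. The operator $\Op F$ is obtained from $F$ by inserting the operators \eqref{fields}, extended periodically, in symmetric order. Wherever $\mathfrak f'=1$ they satisfy the canonical commutation relations
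\[
[\nu_x,u_{y,j}]=\ii(\nabla_j\delta_x)(y),\qquad[\nu_x,\nu_y]=[u_{x,j},u_{y,l}]=0 .
\]
We write these as $[\varphi_i,\varphi_{i'}]=\sfs_{ii'}$. The corresponding Moyal product is determined by
\begin{equation}\label{moyal}
F\star\e^{j\varphi}=F(\varphi+\tfrac12\sfs j)\e^{j\varphi},\qquad\e^{j\varphi}\star F=F(\varphi-\tfrac12\sfs j)\e^{j\varphi}.
\end{equation}
Up to a constant, the symbol of $H$ is the formal power series
\begin{equation}\label{symbol}
\begin{split}
h={}&\lambda^{-2}\sum_{\langle xy\rangle}\Big(2+\lambda\nu_x+\lambda\nu_y-2\sqrt{(1+\lambda\nu_x)(1+\lambda\nu_y)}\cos\lambda u_{xy}\Big)\\
&+\frac g2\sum_x(\nu_x^2-\lambda\nu_x)\\
={}&h_2+\lambda h_3+\lambda^2h_4+\dots-\frac{g\lambda}2\sum_x\nu_x .
\end{split}
\end{equation}
Here $h_n$ is homogeneous of degree $n$, and
\begin{align*}
h_2&=\sum_{\langle xy\rangle}\big(u_{xy}^2+\tfrac14(\nu_x-\nu_y)^2\big)+\frac g2\sum_x\nu_x^2,\\
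h_3&=\frac12\sum_{\langle xy\rangle}(\nu_x+\nu_y)\big(u_{xy}^2-\tfrac14(\nu_x-\nu_y)^2\big).
\end{align*}
The linear term of $h$ commutes with all $\varphi_i$. The \emph{current} $I_{xy}=\lambda\Im a_x^*a_y$ has the symbol $\frac12\partial h/\partial u_{xy}=u_{xy}+O(\lambda)$, and
\begin{equation}\label{cont}
\cL\nu=-2\ii\nabla^*I .
\end{equation}

Let $h^D$ be \eqref{symbol} truncated after the order $\lambda^D$. We put $Y=\rho^{2/5}$ and
\[
\|X\|_\Omega=\limsup_{L\to\infty}\max(\|X\Omega\|,\|\Omega X\|).
\]
This seminorm is invariant under the dynamics. The projection onto the physical space is $\one_{\rm ph}$.

\begin{lemma}\label{calc}
Let $F,F'$ be monomials of degrees $n,n'\leq\fn^{20}$, and let $1\leq D\leq\fn^{20}$. Then
\begin{enumerate}
\item $\|\Op F\|_\Omega\leq K\rho^{3n/8}$;
\item $\|\Op F\Op F'-\Op(F\star F')\|_\Omega+\|\Op(\curl u)\|_\Omega\leq\exp(-\rho^{1/7})$, where the curl is taken on any plaquette;
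\item $\|(\one-\one_{\rm ph})\Op(F)\Omega\|\leq\rho^{-D/10}Y^n$;
\item $\|\cL\Op F-\Op[h^D,F]_\star\|_\Omega\leq\rho^{n+2-D/10}$.
\end{enumerate}
The bound (4) with $n=0$ also holds for the difference between $I_{xy}$ and its truncated symbol. All statements remain true in the presence of factors $U_x^{\pm1}$, with the rule $U_x\nu_xU_x^*=\nu_x+\lambda$.
\end{lemma}
\begin{proof}
Commuting $\nu_x$ with a function of the angles differentiates that function and produces a factor $\lambda$. Hence a product of $n$ fields is a sum of at most $K$ terms $\phi(\theta)u^\alpha\nu^{\alpha'}$, with $|\alpha|+|\alpha'|\leq n$ and $|\phi|\leq K$. We apply this to $(\Op F)^*\Op F$ and separate $u^\alpha$ from $\nu^{\alpha'}$ by the Schwarz inequality. By Theorem \ref{tails} and Lemmas \ref{moments} and \ref{phase}, the $k$-th moment of each field is at most $(C\rho^{3/8})^k$ for $k\leq\fn^C$. H\"older's inequality for commuting operators gives (1).

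In (2) the same reordering leaves only terms that vanish when all the bond angles involved are at most $1$. The curl also vanishes there, because the sum of four such angles around a plaquette is a multiple of $2\pi$. So Lemma \ref{phase} applies.

In (3) at most $2n$ sites can have a negative occupation number. We use $\one(n_x<0)\leq(\lambda\nu_x)^{2D}$ and (1).

For (4), write $a_x^*a_y=U_x^*U_y\sqrt{(n_x+1)_+(n_y)_+}$. Only $O(n)$ bonds contribute to the commutator. We first replace the square root by its Taylor polynomial. The remainder of order $k$ of $\sqrt{(1+s)_+}$ is at most $C^k|s|^k$ for all real $s$. In the factors to its left we move the functions of the angles to the far left and bound them by their suprema, at the cost $K\rho^{n/2}$. Next we replace $U_x^*U_y$ by the Taylor polynomial of $\e^{\ii\lambda u_{xy}}$. Where the angle is at most $1$, the $l$-th derivative of the remainder of order $k$ is at most $K|\lambda u_{xy}|^{k-l}$. Elsewhere we use Lemma \ref{phase}. By (1), each factor $\lambda\varphi_i$ gains $\rho^{-1/8}$, and (4) follows.

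The last two statements have the same proofs.
\end{proof}

The bounds for monomials are uniform in large $L$, so they extend to polynomials by dominated convergence. For each $\rho$ we pass to a sequence $L\to\infty$ along which
\[
\E F:=\lim\langle\Op F\rangle
\]
exists for all polynomials of degree at most $\fn^{20}$. Every sequence has such a subsequence, and no estimate below depends on its choice. Norms and scalar products of vectors $X\Omega$ will be understood in this limit.

\section{Cumulants}

The cumulants $c_n(i_1,\dots,i_n)$ are the derivatives at $0$ of the formal series $\cG(j)=\log\E\e^{j\varphi}$. We do not know whether they are summable. In this section we show that they are summable up to a very small error. Set
\[
D=\lceil\fn^6\rceil,\qquad\kappa=\rho^{-D/100}.
\]
The number $\kappa$ is our infrared cutoff. The heat kernel gives the following bounds for convolution kernels:
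\begin{equation}\label{green}
\begin{gathered}
\|\nabla(\varepsilon+\kappa^2)^{-1}\nabla^*\|_1\leq C\log\kappa^{-1}\leq K,\qquad\|\nabla(\varepsilon+\kappa^2)^{-1}\|_1\leq C\kappa^{-1},\\
\|\kappa^2(\varepsilon+\kappa^2)^{-1}\|_1=1,\qquad\|\kappa^2(\varepsilon+\kappa^2)^{-1}\|_2\leq C\kappa^{3/2}.
\end{gathered}
\end{equation}
For a translation invariant kernel, $\|\cdot\|_1$ means the supremum over the first index of the sum over the others. Define $c^\kappa$ by its blocks
\[
c^\kappa_{\nu\nu}=\frac{2m(e)}{\varepsilon+2g},\qquad c^\kappa_{uu}=\frac{m(e)}2\nabla(\varepsilon+\kappa^2)^{-1}\nabla^*,\qquad c^\kappa_{\nu u}=0 .
\]
Note that $m(e_p)$ is smooth, and that $c^0$ is the thermal covariance of $h_2$.

\begin{thm}\label{cum}
For $n\leq\fn^5$ we have $c_n=c_n'+c_n''$, where both terms are symmetric and translation invariant, $\|c_n''\|_\infty\leq\kappa^{1/3}$, and
\[
|c_1'-\lambda\bar c|+\|c_2'-c^\kappa\|_1\leq K\lambda^2,\qquad\|c_n'\|_1\leq K\lambda\quad(n\geq3).
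\]
The real vector $\bar c$ does not depend on $\rho$.
\end{thm}

\begin{lemma}\label{soft}
For a real summable function $w$ on the bonds, $I(w)=\sum w_{xy}I_{xy}$ satisfies $\|I(w)\|_\Omega\leq C\|w\|_2$.
\end{lemma}
\begin{proof}
Replace $a_x^*a_y$ in $H$ by $\e^{\ii s\lambda w_{xy}}a_x^*a_y$, and similarly for the adjoint. Expansion in the hopping shows that the partition function is maximal at $s=0$ (the diamagnetic inequality). Its second derivative at $0$ gives $(I(w),I(w))_{\rm D}\leq C\|w\|_2^2$. The double commutator in \eqref{duh} is a sum of local terms. By Lemma \ref{moments} it is also at most $C\|w\|_2^2$.
\end{proof}

We call a polynomial \emph{graded} if it has the form $\sum_{k=0}^D\lambda^kR_k$, where $\|R_k\|_1\leq K$ and $R_k$ contains only terms of degrees $k+1,k-1,\dots$. We call $R_0$ its leading term.

\begin{lemma}\label{loop}
There are translation covariant graded polynomials $R_i(\varphi,j)$, with leading terms $(c^\kappa j)_i$, such that the derivatives of order $n\leq D^2$ of
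\[
\E\big(\varphi_i-R_i(\varphi,j)\big)\e^{j\varphi}
\]
at $j=0$ are bounded by $\kappa Y^n$. If $\varphi_i=\nu_x$, the coefficient of $\lambda$ in $R_i$ does not depend on $\rho$.
\end{lemma}
\begin{proof}
Write $m(s)=\beta^{-1}+s\tilde m(s)$. The function $\tilde m(s)/(1+s^2)$ has an exponentially decaying Fourier transform. Thus $\tilde m(\cL)X$ is an integral of $(1+\cL^2)X(t)$ against an exponentially decaying function of $t$.

We apply this to $X=I_{xy}$ and to $X=\lambda^{-1}\cL U_x$. On the level of symbols,
\[
\cL U_x=\lambda U_x\mu_x,\qquad\cL(U_xF)=U_x\big([h,F]_\star+\lambda\mu_x\star F\big),
\]
where $\lambda\mu_x=h|_{\nu_x\to\nu_x-\lambda}-h$. The leading term of $\mu$ is $-\frac12(\varepsilon+2g)\nu$.

The flow of $h_2$ is a linear substitution. Its Fourier multiplier is built from trigonometric polynomials and from $\sin(te_p)/e_p$ and $(1-\cos te_p)/e_p^2$, which are smooth in $p$. Its $l^1$ norm is therefore at most $C(1+|t|)^C$. We expand $X(t)$ in the Dyson series around this flow up to the order $\lambda^D$. The term of order $k$ has degrees $k+1,k-1,\dots$ and norm at most $K(1+|t|)^{\fn^C}$. By Lemma \ref{calc}, used with $30D$ in place of $D$, the truncated series solves the Heisenberg equation up to $\rho^{-D/10}(1+|t|)^{\fn^C}$. Duhamel's formula now gives graded polynomials $Q_{xy}$, $Q_x$ such that
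\[
\tilde m(\cL)I_{xy}=\Op Q_{xy},\qquad m(\cL)U_x=U_x(\beta^{-1}+\lambda\Op Q_x),
\]
up to errors $K\rho^{-D/10}$ in $\|\cdot\|_\Omega$.

Let $F$ be a monomial of degree $n$. We use \eqref{kms} for the pairs $(U_x,\Op(F)U_x^*)$ and $(\nu_x,\Op F)$, compressed to the physical space. Since $\one_{\rm ph}$ commutes with $H$, Lemma \ref{calc}(3) allows us to remove the compression. Let the superscript $+$ denote the shift $\nu_x\to\nu_x+\lambda$. Using \eqref{cont}, we obtain, with errors at most $\rho^{-D/11}Y^n$,
\begin{align*}
\tfrac12\E\big(F\star\mu_x+(\mu_x\star F)^+\big)&=\E\Big(F\star Q_x-(Q_x\star F)^++\frac{F-F^+}{\beta\lambda}\Big),\\
\tfrac12\nabla^*\E(F\star I+I\star F)&=\nabla^*\E\Big([F,Q]_\star+\frac1{2\beta}\frac{\partial F}{\partial u}\Big).
\end{align*}
We pass to the generating function $F=\e^{j\varphi}$, use \eqref{moyal}, and drop the orders beyond $\lambda^D$. To leading order $\cL^2$ acts on $\nu$ as $e^2$. The two identities become
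\begin{align}
\E\big(\tfrac12(\varepsilon+2g)\nu-m(e)j_\nu+\dots\big)\e^{j\varphi}&=0,\label{l1}\\
\nabla^*\E\big(u-\tfrac12m(e)j_u+\dots\big)\e^{j\varphi}&=0,\label{l2}
\end{align}
with errors of the same size. The dots stand for graded polynomials in $(\varphi,j)$ with zero leading term. By Lemma \ref{soft} and \eqref{green} we also have, with an error $C\kappa^{3/2}Y^n$,
\begin{equation}\label{l3}
\kappa^2(\varepsilon+\kappa^2)^{-1}\E(u+\dots)\e^{j\varphi}=0 .
\end{equation}

The operator $\varepsilon+2g$ is invertible on $l^1$, so \eqref{l1} gives the claim for $\nu$. For $u$ we apply $\nabla(\varepsilon+\kappa^2)^{-1}$ to \eqref{l2}, add \eqref{l3}, and use
\begin{equation}\label{hodge}
u=(\varepsilon+\kappa^2)^{-1}(\nabla\nabla^*u+\kappa^2u+\curl^*\curl u).
\end{equation}
The curl is controlled by Lemma \ref{calc}(2), and the remaining terms by \eqref{green}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cum}]
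Let $\E_jF=\E(F\e^{j\varphi})/\E\e^{j\varphi}$. Lemma \ref{loop} says that
\begin{equation}\label{recur}
\partial_{j_i}\cG(j)=\E_jR_i(\varphi,j)+\text{error}.
\end{equation}
We differentiate $n-1$ times at $j=0$. On the left we get $c_n$, and the error is at most $\kappa Y^n$. On the right, a monomial of $R_i$ gives a sum of at most $K$ products of cumulants of order at most $n+D$. Every cumulant in such a product contains at least one variable $\varphi$ of that monomial.

We prove by induction on $k\leq D/10$ that for $n\leq D^2-kD$ there is a decomposition with
\[
\|c_n'\|_1\leq\|c^\kappa\|_1+1,\qquad\|c_n''\|_\infty\leq\rho^{-k/20}Y^n .
\]
For $k=0$ we take $c_n'=0$ and use Lemma \ref{calc}(1). For the induction step we insert the decomposition into \eqref{recur}. The new $c_n'$ is the symmetrized sum of the terms that contain no $c''$. In them we can sum first over the external indices and then over the indices of $R_i$. This gives
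\[
\|c_n'-\delta_{n2}c^\kappa\|_1\leq K\lambda,
\]
with $K$ independent of $k$. The other terms are estimated in the supremum norm. A monomial with $l\geq1$ variables $\varphi$ carries at least the factor $\lambda^{\max(1,l-1)}$. So we gain $K\lambda Y\leq\frac12\rho^{-1/20}$, which completes the induction. For $k=\lfloor D/10\rfloor$ and $n\leq\fn^5$ we get $\|c_n''\|_\infty\leq\kappa^{1/3}$.

The terms of order $\lambda$ in $R_i$ have degree $2$ or $0$. Their contribution to $c_2'$ therefore contains $c_1'$ or $c_3'$, and it is $O(K\lambda^2)$. Their contribution to $\E\nu_x$ is $\lambda$ times the $c^0$-expectation of a fixed polynomial, up to $O(K\lambda^2)$. Finally, $\E u=0$ by the symmetry $\theta\to-\theta$.
\end{proof}

\section{Effective Liouvillean}\label{s:eff}

A \emph{leg} is a pair $k=(p,\sigma)\in\T^3\times\{\pm\}$. We set $\bar k=(-p,-\sigma)$, $\omega_k=\sigma e_p$, $\int\dd k=\sum_\sigma\int\dd p$ and
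\[
A_k=\sum_x\e^{\ii px}\Big(\frac{\sqrt{\varepsilon_p+2g}}2\,\nu_x-\frac{\ii\sigma}{\sqrt{\varepsilon_p}}(\nabla^*u)_x\Big).
\]
Then $A_k^*=A_{\bar k}$ and $[h_2,A_k]_\star=\omega_kA_k$. Up to delta functions, $[A_{\bar k},A_k]_\star=\omega_k$, and the $c^0$-covariance of $A_{\bar k}$ and $A_k$ is $m_k=m(\omega_k)$. The two-point function is thus
\[
w_k=m_k+\frac{\omega_k}2=\frac{\omega_k}{1-\e^{-\beta\omega_k}},
\]
which is bounded above and below. Let $\cF$ be the Fock space of sequences of symmetric functions of the legs, with $\|\psi\|^2=\sum_nn!\int|\psi_n|^2\prod_iw_{k_i}\dd k_i$.

Let $\iota\psi$ be the kernel of $\sum_n\int\psi_nA_{k_1}\cdots A_{k_n}$ in the variables $\varphi$. Conversely, let $\varpi$ act on kernels by the substitution
\begin{equation}\label{subst}
\nu_x=\int\frac{\e^{-\ii px}}{\sqrt{\varepsilon_p+2g}}A_k\,\dd k,\qquad u_{x,j}=\nabla_j\int\frac{\ii\sigma\e^{-\ii px}}{2\sqrt{\varepsilon_p}}A_k\,\dd k .
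\end{equation}
Both maps act on each leg by a bounded multiplier. We have $\varpi\iota=\one$, and $\Pi=\iota\varpi$ projects onto the longitudinal part of $u$.

Inserting \eqref{subst} gives $h_3=\frac1{3!}\int V(k_1,k_2,k_3)A_{k_1}A_{k_2}A_{k_3}$, integrated over $p_1+p_2+p_3=0$, where
\[
V=-\frac14\prod_{i=1}^3(\varepsilon_i+2g)^{-1/2}\sum_{\rm cyclic}(\varepsilon_2+\varepsilon_3-\varepsilon_1)\Big(1+\frac{\sigma_2\sigma_3}{S_2S_3}\Big).
\]
For the signs $(-,+,+)$ this is $M/\sqrt{e_1e_2e_3}$. By \eqref{subst}, $V$ is a finite sum of products of bounded functions of single legs, whose $l$-th derivatives are $O(|p|^{-l})$. Define, with $p=p_1+p_2$,
\begin{align}
(t^+\psi)(k_1,k_2)&=\sum_\sigma V(k_1,k_2,\bar k)\,\omega_k\,\psi(k),\label{tplus}\\
(t^-\psi)(k)&=\sum_{\sigma_2}\int V(k_1,k_2,\bar k)(\omega_1m_2+\omega_2m_1)\psi(k_1,k_2)\,\dd k_1.\label{tminus}
\end{align}
Since $m$ is even and smooth, $\omega_1m_2+\omega_2m_1=O(|\omega_1+\omega_2|)$.

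If $t$ replaces $l$ legs by $l'$ legs, its second quantization acts on $n$ legs as $\binom nl\frac1{l'!}\Sym(t\otimes\one)$. Let $V^\pm$ be the second quantizations of $t^\pm$, and let $H_0=\dd\Gamma(\omega)$. The total momentum is denoted by $P$.

A vector, or a kernel, is \emph{tame} if it has at most $C\fn$ legs and can be written in position space as $f^\sharp+f^\flat$ with
\begin{equation}\label{tame}
\|f^\sharp\|_1+\kappa^{-1}\|f^\flat\|_2\leq\rho^{C\fn^2}.
\end{equation}
The maps $\iota$ and $\varpi$ increase the left side of \eqref{tame} by at most a factor $K$. Indeed, $\nabla(\varepsilon+\kappa^2)^{-1/2}$ has $l^1$ norm at most $K$, and it differs from $\nabla\varepsilon^{-1/2}$ by $O(\kappa^{3/2})$ in $l^2$.

The \emph{Wick polynomials} of $\E$ are defined by
\[
\e^{j\varphi-\cG(j)}=\sum_n\frac1{n!}\wick{j^{\otimes n}}
\]
and by linearity. For tame $\psi\in\cF$ we set $J\psi=\Op\big(\wick{(\iota\psi)^\sharp}\big)\Omega$. By Lemma \ref{gram} below, another choice of the decomposition changes $J\psi$ by $O(\lambda^5)$.

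\begin{thm}\label{eff}
There is an operator
\[
T=H_0+\lambda(V^++V^-)+\lambda^2\big(\dd\Gamma(\Sigma_1)+Q\big),
\]
which preserves tameness, such that for tame $\psi,\psi'$
\begin{gather}
|(J\psi'|J\psi)-(\psi'|\psi)|\leq K\lambda\|\psi'\|\|\psi\|+\lambda^{10},\label{iso}\\
\|\cL J\psi-JT\psi\|\leq K\lambda^3(\|\psi\|+1).\label{inter}
\end{gather}
The function $\Sigma_1(k)=-\Sigma_1(\bar k)$ is real and independent of $\rho$, and its $l$-th derivatives are $O(|p|^{1-l})$. The operator $Q$ is a sum of second quantizations of momentum conserving operators of the following types:
\begin{enumerate}
\item[(a)] one leg to one leg of the opposite sign, with kernel $O(|p|)$;
\item[(b)] one leg to three legs, with a bounded kernel;
\item[(c)] two legs $k_1,k_2$ to two legs, with kernel $O(|\omega_1+\omega_2|)$;
\item[(d)] three or more legs to one leg, with kernel bounded by $K$.
\end{enumerate}
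\end{thm}

In the rest of this section, \emph{negligible} means $O(\rho^{-c\fn^4})$.

\begin{lemma}\label{gram}
Let $f,f'$ be kernels of degree at most $2\fn^4$, with $l^1$ norms at most $\rho^{\fn^3}$. Up to a negligible error,
\[
\big(\Op(\wick{f'})\Omega\big|\Op(\wick f)\Omega\big)=(\varpi f'|\varpi f)+O(K\lambda)\|\varpi f'\|\|\varpi f\| .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{calc}(2) and \eqref{moyal}, the left side has the generating function
\[
\exp\big(\cG(\bar j'+j)-\cG(\bar j')-\cG(j)+\tfrac12\bar j'\sfs j\big).
\]
Thus it is a sum of products of cumulants and of factors $\sfs$, each of which connects $f'$ with $f$.

Let $\Pi_\kappa$ be $\Pi$ with $\varepsilon^{-1}$ replaced by $(\varepsilon+\kappa^2)^{-1}$. By \eqref{hodge}, \eqref{green}, Theorem \ref{cum} and $\E u=0$, each component of $(\one-\Pi_\kappa)u$ has seminorm $O(\kappa^{1/6})$. By the Schwarz inequality, every cumulant containing such a component is negligible. So are its commutators with the fields. Hence we may replace $f$ by $\Pi_\kappa f$, and likewise $f'$.

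Next we drop the negligible terms $c_n''$. By the Schur test, each $c_n'$ defines an operator on $l^2$ of norm at most $C\|c_n'\|_1$. Now we can replace $\Pi_\kappa f$ by $\Pi f$, because $\|(\Pi_\kappa-\Pi)f\|_2\leq K\kappa\|f\|_1$. For the same reason we can replace $c^\kappa$ by $c^0$. The products of factors $c^0+\frac12\sfs$ give the scalar product of $\cF$. All other products are $O(K\lambda)$ by Theorem \ref{cum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eff}]
Lemma \ref{gram} gives \eqref{iso}. To prove \eqref{inter}, truncate $h$ after the order $\lceil\fn^4\rceil$. By Lemma \ref{calc}(4) the resulting error is negligible. Set
\[
\Xi(\varphi,j)=h(\varphi+\tfrac12\sfs j)-h(\varphi-\tfrac12\sfs j).
\]
Then
\begin{equation}\label{gen}
[h,\e^{j\varphi-\cG(j)}]_\star=\Xi\,\e^{j\varphi-\cG(j)}=\sum_{l'}\frac1{l'!}\E_j\big(\partial_\varphi^{l'}\Xi\big)\cdot\partial_j^{l'}\e^{j\varphi-\cG(j)} .
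\end{equation}
The second equality is linear in $\Xi$, and it is obvious when $\Xi$ is an exponential in $\varphi$. The part of degree $l$ in $j$ of $\E_j\partial_\varphi^{l'}\Xi$ replaces $l$ legs by $l'$ legs. Here $l\geq1$, since $\Xi(\varphi,0)=0$.

The terms with $l'=0$ are negligible, because the Gibbs state is stationary. The terms containing $c_n''$ are negligible as operators on $l^1$. The remaining terms have translation invariant summable kernels with $l,l'\geq1$. Hence they are bounded on $l^1$ and on $l^2$, and their Fourier transforms are bounded. By Lemma \ref{gram} it suffices to compute them between $\varpi$ and $\iota$, modulo $O(K\lambda^3)$. We use Theorem \ref{cum} and obtain the following list.

For $l=l'=1$ we get the commutator with the quadratic form whose Hessian is $\E\partial_\varphi^2h$. This form is $h_2$ plus $\lambda^2$ times a fixed real form of finite range. It gives $H_0$, $\Sigma_1$ and (a).

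For $l=1$ and $l'=2,3$ we get $\lambda V^+$ and (b).

For $l=2$ and $l'=1,2$ we get $\lambda\,\partial^3h_3(\sfs j,c^0j,\cdot)$ and $\lambda^2\partial^4h_4(\sfs j,c^0j,\cdot,\cdot)$. After symmetrization both contain the factor $\omega_1m_2+\omega_2m_1$. They give $\lambda V^-$ and (c).

For $l\geq3$ and $l'=1$ we get terms of size $K\lambda^2$, coming from $\lambda h_3$ together with $c_l'$, and from $\lambda^2h_4$. They give (d).

All other terms are $O(K\lambda^3)$. The listed operators are built from $\iota$, $\varpi$ and summable kernels, so they preserve tameness.
\end{proof}

\section{Resonances}\label{s:res}

Fix a leg $k=(p,\sigma)$ with $p\neq0$, and signs $\sigma_1,\sigma_2$. Throughout this section $r=p-q$ and
\[
\Phi(q)=\sigma_1e_q+\sigma_2e_r-\sigma e_p,\qquad\fd=\begin{cases}1,&\sigma_1=\sigma_2,\\|p|,&\sigma_1\neq\sigma_2.\end{cases}
\]
The kernel of $t^+$ is $O(|p|)$ and that of $t^-$ is $O(\fd)$. Let $\cZ$ consist of $0$ and the eight points $(\pm\frac\pi2,\pm\frac\pi2,\pm\frac\pi2)$. The second largest singular value of a matrix is denoted by $s_2$. The next lemma contains all that we need to know about the dispersion relation. It is proven in the Appendix.

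\begin{lemma}\label{alg}
Let $g\geq3/2$.
\begin{enumerate}
\item There is $E_*>0$ such that $|\nabla\Phi|+s_2(\nabla^2\Phi)\geq c\,\fd$ wherever $|\Phi|\leq E_*$.
\item For each $p\neq0$ there are only finitely many $q\neq0,p$ with $\Phi=0$ and $\nabla\Phi=0$.
\item The map $\nabla e$ has finite fibers, and $\nabla^2e$ has rank at least $2$ outside $\cZ$.
\end{enumerate}
\end{lemma}

For small $\delta>0$ let $\chi_\delta$ be the product of the functions $1-\chi(X/\delta)$, where $X$ runs over
\[
|p|,\qquad|q-z|,\ |r-z|\quad(z\in\cZ),\qquad(\Phi^2+|\nabla\Phi|^2)^{1/2}.
\]

\begin{lemma}\label{dos}
Let $0<\eta\leq1/2$ and $E\in\rr$.
\begin{enumerate}
\item For every cube $B$ of side $R$,
\[
\int_{B\cap\{|\Phi|\leq E_*\}}\frac{\fd\,\dd q}{|\Phi-E|+\eta}\leq CR\log^2\eta .
\]
If $|E|\leq E_*/2$, the restriction $|\Phi|\leq E_*$ can be dropped.
\item If $|E|\leq E_*/2$, then $\displaystyle\int\frac{(1-\chi_\delta)|p|\fd\,\dd q}{|\Phi-E|+\eta}\leq C\delta^c\log^2\eta$.
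\item There is $c>0$ such that $\{|\Phi-E|\leq\eta\}$ has volume at most $C\eta^c$ whenever $\fd\geq\eta^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By a dyadic decomposition, it suffices to show that the set of $q\in B$ with $|\Phi|\leq E_*$ and $|\Phi-E|\leq\eta$ has volume at most $CR\eta|\log\eta|/\fd$. Where $|\nabla\Phi|\geq c\fd/2$, this follows from the coarea formula and (A1). Elsewhere $s_2\geq c\fd/2$.

Consider the part of a level surface where $\tau\leq|\nabla\Phi|\leq2\tau$. Each tangent plane contains a unit vector $v$ with $|\nabla^2\Phi\,v|\geq s_2$. So at each point one of the nine maps $(\partial_i\Phi,q_j)$ has Jacobian at least $c\fd$ on the surface. By (A1) these maps have bounded multiplicity there, and their images have area $O(\tau R)$. Hence this part of the surface has area $O(\tau R/\fd)$. By the coarea formula, each dyadic $\tau\geq\eta$ contributes $O(R\eta/\fd)$ to the volume. Where $|\nabla\Phi|\leq\eta$, we argue in the same way with the maps $(\partial_i\Phi,q_j,q_l)$.

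(2) By Lemma \ref{alg}(2) and (A1), the number of solutions of $\Phi=\nabla\Phi=0$ is bounded by some $N$. By compactness, for each $R$ there is $\delta>0$ with the following property. For all $|p|\geq R$, the set $\{|q|,|r|\geq R,\ \Phi^2+|\nabla\Phi|^2\leq\delta^2\}$ can be covered by $N$ balls of radius $R$. The supremum of such $\delta\leq1$ is semialgebraic in $R$. By (A2) we can take $R=\delta^c$. So for $|p|\geq\delta^c$ the support of $1-\chi_\delta$ is covered by $N+18$ balls of radius $\delta^c$, and (1) applies. For $|p|\leq\delta^c$ we use (1) and the factor $|p|$.

(3) Because of its conical singularity, $\Phi$ is not constant. This remains true at $p=0$ if $\sigma_1=\sigma_2$. By analyticity, $\Phi$ is not constant on any ball. By compactness and (A2), for $\fd\geq\eta^c$ the set in question contains no ball of radius $\eta^c$. Thus it lies in the $\eta^c$-neighborhood of its boundary, and (A1) applies.
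\end{proof}

\begin{lemma}\label{disp}
If $\phi$ is supported at distance at least $\delta/2$ from $\cZ$, then
\[
\sup_{x\in\zz^3}\Big|\int\phi(r)\e^{\ii xr-\ii te_r}\dd r\Big|\leq\delta^{-C}(1+|t|)^{-1-c}\|\phi\|_{C^4}.
\]
\end{lemma}
\begin{proof}
We may assume that $t$ exceeds a large power of $1/\delta$. By Lemma \ref{alg}(3) and (A2), $s_2(\nabla^2e)\geq\delta^C$ on the support. As in the previous proof, the part of the support where $|\nabla e-x/t|\leq t^{-1/4}$ is covered by a bounded number of balls of radius $R=t^{-c}$, where $c\leq1/8$. Take a partition of unity on the scale $R$. Outside the balls, three integrations by parts give $\delta^{-C}t^{-3/2}$. On each ball we use stationary phase in two nondegenerate directions and integrate trivially in the third. This gives $\delta^{-C}R/t$.
\end{proof}

The regularized second order self-energy is
\begin{equation}\label{self}
\Sigma_2^\delta(k)=-\frac12\sum_{\sigma_1,\sigma_2}\int\chi_\delta\frac{V(k_1,k_2,\bar k)^2\,\omega_k(\omega_1m_2+\omega_2m_1)}{\Phi-\ii0}\,\dd q .
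\end{equation}

\begin{lemma}\label{sigma}
\begin{enumerate}
\item On the support of $\chi_\delta$, let $\|a\|_{C^2}\leq\delta^{-C}$, $\|z\|_{C^2}\leq\epsilon\leq\delta^2$ and $\Im z>0$. Then
\[
\Big|\int\chi_\delta\,a(q)\Big(\frac1{\Phi-z(q)}-\frac1{\Phi-\ii0}\Big)\dd q\Big|\leq\delta^{-C'}\epsilon^{1/3}.
\]
\item The function $\Sigma_2^\delta$ is smooth, and its derivatives are bounded by powers of $1/\delta$. There is a bounded continuous $\Sigma_2$ with $|\Sigma_2^\delta-\Sigma_2|\leq C\delta^c$. Moreover,
\[
0\leq-\Im\Sigma_2^\delta(k)\leq-\Im\Sigma_2(k)=\gamma_p .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Where $|\Phi|\geq\delta/8$, (1) is obvious. Where $|\Phi|\leq\delta/4$ we have $|\nabla\Phi|\geq\delta/4$. There we put $X=\nabla\Phi\cdot\nabla$, write
\[
\frac1{\Phi-z}=\frac{X\log(\Phi-z)}{X(\Phi-z)},
\]
and integrate by parts. We then compare the logarithms separately for $|\Phi|\leq\epsilon^{1/2}$ and for $|\Phi|\geq\epsilon^{1/2}$. This proves (1). Repeated integration by parts gives the smoothness of $\Sigma_2^\delta$.

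In $\Sigma_2^\delta-\Sigma_2^{\delta'}$ with $\delta/2\leq\delta'\leq\delta$, we replace $\ii0$ by $\ii\delta^C$ with a large $C$. By (1) this costs at most $\delta$. What remains is $O(\delta^c\log^2\delta)$ by Lemma \ref{dos}(2). Summing over dyadic $\delta$ gives the convergence.

On the surface $\Phi=0$ we have
\begin{equation}\label{shell}
\omega_1m_2+\omega_2m_1=\frac{\omega_1\omega_2}2\Big(\coth\frac{\beta\omega_1}2+\coth\frac{\beta\omega_2}2\Big)=\omega_k\frac{w_1w_2}{w_k}.
\end{equation}
So the numerator in \eqref{self} is nonnegative there. By monotone convergence, equal signs give the Beliaev term of \eqref{gamma}, and opposite signs give the Landau term.
\end{proof}

We put $\Sigma=\Sigma_1+\Sigma_2$, $\tilde e_p=\Re\Sigma(p,+)$ and $\Sigma^\delta=(1-\chi(|p|/\delta))\Sigma_1+\Sigma_2^\delta$.

\section{Kinetic limit}\label{s:kin}

We treat the two parts of Theorem \ref{main} together. In each case a test function $f$ defines a tame vector $\psi^f$ with $n_*$ legs.

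\emph{Case 1.} Here $n_*=1$ and $f\in C_{\rm c}^\infty(\T^3\setminus\{0\})$, with the norm of $L^2((1+N_p)\dd p)$. We set
\[
\psi^f(p,+)=\frac{f(p)}{\sqrt{e_p}},\quad\psi^f(p,-)=0,\qquad E_0=e_P,\qquad\cA=\tilde e-\ii\gamma .
\]

\emph{Case 2.} Here $n_*=2$, and $\psi^f$ vanishes for equal signs. We set
\[
\psi^f\big((p,+),(-q,-)\big)=\frac{\rho^{3/2}f(\rho(p-q),q)}{2\sqrt{e_pe_q}},\qquad E_0=0,\qquad\cA=\xi\cdot\nabla e-\ii\cC .
\]

In both cases $(\psi^{f'}|\psi^f)\to(f'|f)$. Up to $o(1)$, the vector $J\psi^f$ equals $L^{-3/2}\sum_pf(p)b_p^*\Omega$ in Case 1 and $W(f)\Omega$ in Case 2. This section is devoted to the following statement, from which Theorem \ref{main} will follow quickly.

\begin{thm}\label{quasi}
Let $\eta=\Im\zeta\geq2+6\sup\gamma$, let $f,f_1$ be test functions and $\epsilon>0$. For large $\rho$ there is a tame $\psi$ with $\|\psi\|\leq K$, whose component with $n_*$ legs is $\psi^f+o(1)$, such that
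\[
\big\|\big(\rho(T-E_0)-\zeta\big)\psi-\psi^{f_1}\big\|\leq\|(\cA-\zeta)f-f_1\|+\epsilon .
\]
\end{thm}

We take $\delta=\lambda^{c_0}$, with $c_0>0$ so small that each of the finitely many expressions $\delta^{-C}\lambda^c$ below is at most $\lambda^{c/2}$. The exponents in these expressions do not depend on $c_0$. Set
\[
\hat H=H_0-E_0,\qquad\chi_0=\chi(4\hat H/E_*),\qquad\sh=\one(|\hat H|\leq\lambda^{1/2}).
\]
Fix a large $n_0$, independent of $\rho$. The \emph{additional damping} is
\[
\alpha_n=0\quad(n<n_0),\qquad\alpha_{n_0}=n_0^4,\qquad\alpha_{n+1}=\alpha_n^{3/2}\quad(n\geq n_0).
\]
Let $n_1$ be the first index with $\alpha_{n_1}\geq\lambda^{-1}$. Then $n_1\leq n_0+3\fn$ and $\lambda^2\alpha_{n_1}\leq\lambda^{1/2}$. Our ansatz is
\begin{gather}
\psi_{n_*}=\psi^f,\qquad\psi_{n+1}=-\lambda G_{n+1}V^+\chi_0\psi_n\quad(n_*\leq n<n_1),\label{ansatz}\\
G_n=\big(\hat H+\lambda^2(\dd\Gamma(\Sigma^\delta)-\zeta-\ii\alpha_n)\big)^{-1}=\ii\int_0^\infty\e^{-\ii sG_n^{-1}}\dd s .\label{prop}
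\end{gather}

These vectors are tame. Indeed, $H^2(\T^3)$ embeds in the Wiener algebra, so $\e^{-\ii s\omega}$ and $\e^{-\ii s(\omega+\lambda^2\Sigma^\delta)}$ have Wiener norm at most $C(1+s)^2$ for $s\geq0$. By \eqref{prop} and Fourier inversion, $G_n$ and $\chi_0$ have Wiener norm at most $\rho^{C\fn}$.

Below, $\tilde V$ denotes either $V^-$ or $(V^+)^*$. It is the second quantization of an operator $t$ that absorbs two legs and has kernel $O(\fd)$. For $(V^+)^*$ this kernel is obtained from \eqref{tminus} by replacing the left side of \eqref{shell} with the right side. Let $V_\delta^+$ be $V^+$ with the kernel multiplied by $\chi_\delta$. The \emph{resonant parts} $t_{\rm r}^+$, $V_{\rm r}^+$ carry the factor $\chi_\delta\chi(4\Phi/\delta)$, and $t_{\rm r}$ carries the factor $\chi(\Phi/E_*)$. The exponents $c$ below do not depend on $n_0$.

\begin{lemma}\label{basic}
\begin{enumerate}
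\item We have
\begin{gather*}
\big\||G_{n+1}|^{1/2}V^+\chi_0\big\|+\big\|\chi_0\tilde V|G_{n+1}|^{1/2}\big\|+\big\||G_{n+1}|^{1/2}V_{\rm r}^+\big\|\leq K,\\
\big\||G_{n+1}|^{1/2}(V^+-V_\delta^+)\chi_0\big\|\leq K\delta^c .
\end{gather*}
\item $\|\psi_{n+1}\|^2\leq K\|\psi_n\|^2/(1+\alpha_{n+1})$, $\ \|\psi_n\|\leq K$ and $\|\hat H\psi_n\|\leq K\lambda$.
\item If $n>n_*$ and $R\geq\lambda$, then $\|\one(|p_1+p_2|\leq R)\psi_n\|\leq KR^{1/2}$.
\item Consider a momentum conserving operator that absorbs two legs with kernel $O(\fd)$, or at least three legs with a bounded kernel. Its product with $\sh$ on the right has norm at most $K\lambda^c$. The same holds for emitted legs, with $\sh$ on the left.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Sigma^\delta$ is bounded and $\Im\Sigma^\delta\leq0$, we have $|G_n|\leq K(|\hat H|+\lambda^2)^{-1}$. For a fixed decaying leg and fixed spectators, $\hat H$ after the emission equals $\Phi-E$, where $|E|\leq E_*/4$ on the support of $\chi_0$. So (1) follows from Lemma \ref{dos}(1),(2).

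Part (2) follows from (1), from $\|G_n\|\leq\lambda^{-2}(1+\alpha_n)^{-1}$, and from $\|\hat HG_n\|\leq K$.

Part (3) is proven by induction. If neither of the two legs is new, we use the induction hypothesis. If one is new, it is confined to a ball of radius $R$, and Lemma \ref{dos}(1) applies. If both are new, their parent has $|p|\leq R$, and we use Lemma \ref{dos}(1) with $|p|^2\leq CR\fd$.

In (4), $\sh$ restricts the integration to a set of volume $O(\lambda^c)$ by Lemma \ref{dos}(3), unless $\fd\leq\lambda^c$. For two legs the kernel is small in the exceptional case. For more legs the exceptional case has small volume.
\end{proof}

We have to show that legs which have been emitted do not recombine later. Let $H_{12}=\sum_{i=1,2}(\omega+\lambda^2\Sigma^\delta)(k_i)$, let $t_{\rm r}$ act on the first two legs, and set
\[
\cO(\psi)^2=\int_0^\infty\e^{-\lambda^2s}\|t_{\rm r}\e^{-\ii sH_{12}}\psi\|^2\dd s .
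\]
When an emission is followed by an absorption, the absorbed pair shares two, one or no legs with the emitted pair. We call such terms \emph{direct}, \emph{exchange} and \emph{disconnected}, respectively.

\begin{lemma}\label{out}
\begin{enumerate}
\item For a direct or exchange term,
\[
\|t_{\rm r}\e^{-\ii sH_{12}}t_{\rm r}^+\|\leq K\delta^{-C}(1+\lambda^2s)^C(1+s)^{-1-c}.
\]
For an exchange term this also holds without the factors $\chi(4\Phi/\delta)$ and $\chi(\Phi/E_*)$.
\item For a disconnected term,
\[
\|t_{\rm r}G_{n+1}t_{\rm r}^+\psi\|^2\leq K\int_0^\infty\e^{-2\lambda^2s}\|t_{\rm r}\e^{-\ii sH_{12}}\psi\|^2\dd s .
\]
\item $\cO(\psi)\leq K\|\psi\|$, and $\cO(\psi_n)\leq\lambda^c$ for $2\leq n\leq n_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In a direct term $|\nabla\Phi|\geq\delta/4$, and we integrate by parts twice. In an exchange term we write both vertices as superpositions of products of functions of single legs. For this we expand the cutoff of the emission in a Fourier series, at the cost $\delta^{-C}$, and represent $\chi(\Phi/E_*)$ as a Fourier integral in $\Phi$. Apart from bounded multipliers, each product transfers a momentum $r$ from one leg to another with a weight $\phi(r)\e^{\mp\ii se_r}$. Here $\phi$ includes the factor $\e^{-\ii s\lambda^2\Sigma^\delta}$. In position space this is multiplication by the integral in Lemma \ref{disp}.

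(2) Let $Z(q)=\Phi(q)-E+z(q)$, where $E$ is real, $|z|\leq K\lambda^2$ and $\Im z\leq-\lambda^2/2$. For $y\in L^2(0,\infty)$ let $\hat y(Z)=\int_0^\infty\e^{-\ii sZ}y(s)\dd s$. Then $|\hat y(Z)|^2$ is bounded by the Poisson integral of its boundary values. Lemma \ref{dos}(1) therefore gives
\begin{equation}\label{kato}
\int_{|\Phi|\leq E_*}\fd^2|\hat y(Z(q))|^2\dd q\leq K\|y\|^2 .
\end{equation}
We insert \eqref{prop} into the left side of (2). The operator $t_{\rm r}\e^{-\ii sH_{12}}$ commutes with the emission and with the evolution of the other legs. It remains to apply \eqref{kato} to $y(s)=\e^{-\lambda^2(1+\alpha_{n+1})s}t_{\rm r}\e^{-\ii sH_{12}}\psi$.

(3) The first bound is the dual of \eqref{kato}. By Lemma \ref{basic}(2) we have $\|(\one-\sh)\psi_n\|\leq K\lambda^{1/2}$. An emission with $|\Phi|\geq\delta/8$ from the range of $\sh$ leads to $|G_{n+1}|\leq C/\delta$. Together with Lemma \ref{basic}(1) this shows that
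\[
\psi_{n+1}=-\lambda G_{n+1}V_{\rm r}^+\psi_n+O(\lambda^c).
\]
By (1) and \eqref{prop}, the direct and exchange terms of $\e^{-\lambda^2s/2}t_{\rm r}\e^{-\ii sH_{12}}\lambda G_{n+1}V_{\rm r}^+\psi_n$ are bounded by $K\lambda\delta^{-C}(1+s)^{-c}\e^{-\lambda^2s/4}$. For $c<1/2$ the $L^2(\dd s)$ norm of this is at most $K\delta^{-C}\lambda^{2c}$. For the disconnected terms we apply (2) to $\e^{-\ii sH_{12}}\psi_n$ and use
\[
\lambda^2\int_0^{s'}\e^{-\lambda^2s-2\lambda^2(s'-s)}\dd s\leq\e^{-\lambda^2s'}.
\]
Altogether, $\cO(\psi_{n+1})\leq K(\cO(\psi_n)+\lambda^c)$. In Case 1 the first step has no disconnected term. In Case 2 we have $\fd=O(\lambda^2)$ on the support of $\psi_2$, so $\cO(\psi_2)=O(\lambda)$. Since $n_1=O(\fn)$, the iteration costs only a factor $K$.
\end{proof}

\begin{lemma}\label{key}
Let $n_*\leq n<n_1$, with $n\geq3$ in Case 2. Then
\[
\big\|\sh V^-G_{n+1}V^+\chi_0\psi_n+\dd\Gamma(\Sigma_2^\delta)\psi_n\big\|\leq\lambda^c .
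\]
The same holds for $(V^+)^*$ in place of $V^-$, with $\Sigma_2^\delta$ replaced by a bounded function that has the same imaginary part.
\end{lemma}
\begin{proof}
By Lemma \ref{basic}(1) we can replace $V^+$ by $V_\delta^+$, and each of the three kinds of terms has norm at most $K$. So we can insert or remove $\sh$ and $\chi_0$ in front of $\psi_n$.

Consider the direct terms, with $\sh$ on both sides. Since $|p|\geq\delta/2$, the sign of the leg cannot change. Each such term is multiplication by minus the integral \eqref{self}, with $\ii0$ replaced by a function $z$ such that $\Im z>0$ and $\|z\|_{C^2}\leq C\lambda^{1/2}$. By Lemma \ref{sigma}(1) they add up to $-\dd\Gamma(\Sigma_2^\delta)+O(\lambda^c)$. For $(V^+)^*$ the imaginary part is the same by \eqref{shell}.

In an exchange term we may assume, by Lemma \ref{basic}(3), that the total momentum of the two incoming legs is large enough for Lemma \ref{dos}(3) to apply. We split the integral \eqref{prop} at $s_0$. The part $s\geq s_0$ has norm at most $K\delta^{-C}s_0^{-c}$ by Lemma \ref{out}(1). The part $s\leq s_0$ has a kernel bounded by $Cs_0$. On the range of $\sh$ its norm is at most $Ks_0\lambda^c$, by Lemma \ref{dos}(3). We choose $s_0=\lambda^{-c/2}$.

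In a disconnected term, the part with both vertices resonant is small by Lemma \ref{out}(2),(3). In the remaining part $|G_{n+1}|\leq C/\delta$, because of the projections $\sh$. So Lemma \ref{basic}(4) applies.
\end{proof}

At the first step of Case 2 the exchange terms survive. They produce the gain terms of the collision operator.

\begin{lemma}\label{two}
In Case 2, $\ \|\sh V^-G_3V^+\psi^f-\ii\psi^{\cC f}\|\to0$.
\end{lemma}
\begin{proof}
Fix the two outgoing legs. Their total momentum is $\lambda^2\xi$, with $\xi$ bounded. The expression is a sum of two integrals, according to which outgoing leg comes from the absorbed pair. Apart from the factor $\rho^{3/2}$, each has the form $\int a(q)(\Phi-z(q))^{-1}\dd q$, with $a=O(\fd)$ and $\|z\|_{C^2}\leq\lambda^2\delta^{-C}$.

By Lemma \ref{dos}(1) these integrals are bounded by $K$. So outgoing momenta $|p|\leq\delta^{c/2}$ give a vanishing contribution to the norm. This includes all outgoing pairs of equal signs allowed by $\sh$. For $|p|\geq\delta^{c/2}$ we insert $\chi_\delta$, using Lemma \ref{dos}(2). By Lemma \ref{sigma}(1) we can then replace $z$ by $\ii0$ and set the total momentum to zero in the vertices, keeping $\xi$ as a parameter of $f$.

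Put $\mathsf f(k)=\sigma f(\xi,\sigma p)$, so that $\mathsf f(\bar k)=-\mathsf f(k)$. Up to a common factor,
\[
\psi^f(k,\bar k)=\frac{\mathsf f(k)}{\omega_k},\qquad(V^+\psi^f)(k_1,k_2,k_3)=-\frac V3\sum_{i=1}^3\mathsf f(k_i).
\]
Hence the value of $V^-G_3V^+\psi^f$ at $(\bar k_3,k_3)$ becomes
\[
-\frac12\sum_{\sigma_2}\int\chi_\delta\frac{V^2(\omega_1m_2+\omega_2m_1)\sum_i\mathsf f(k_i)}{\omega_1+\omega_2+\omega_3-\ii0}\,\dd k_1
\]
plus the same expression with $\bar k_3$ in place of $k_3$. When all $k_i$ are replaced by $\bar k_i$, the numerator is unchanged and $\sum_i\omega_i$ changes sign. So the principal values cancel, and we are left with
\[
-\ii\pi\sum_{\sigma_2}\int\chi_\delta V^2(\omega_1m_2+\omega_2m_1)\,\delta(\omega_1+\omega_2+\omega_3)\sum_i\mathsf f(k_i)\,\dd k_1 .
\]
Take $k_3=(-p,-)$ and use \eqref{shell}. As $\delta\to0$, this converges boundedly to $\ii/e_p$ times
\begin{align*}
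&\pi\int M(q,r)^2(1+N_q+N_r)\big(f(p)-f(q)-f(r)\big)\delta(e_p-e_q-e_r)\,\dd q\\
&+2\pi\int M(p,q)^2(N_q-N_{p+q})\big(f(p)+f(q)-f(p+q)\big)\delta(e_{p+q}-e_p-e_q)\,\dd q,
\end{align*}
where $r=p-q$. By \eqref{coll}, this is $(\cC f)(p)$.
\end{proof}

Here $\psi^{\cC f}$ is defined by the same formula as $\psi^f$, restricted to momenta $|q|\geq\delta^{c/2}$.

The next lemma says that the cascade of decays does not explode. It is the reason why we reach all kinetic times.

\begin{lemma}\label{decay}
If $n_0$ is large, then for large $\rho$ we have $\|\psi_n\|\leq\alpha_n^{-9/8}$ for $n_0\leq n\leq n_1$.
\end{lemma}
\begin{proof}
Let $\bar\gamma=\eta/6\geq\sup\gamma$ and $F_n=-(\psi_n|\dd\Gamma(\Im\Sigma^\delta)\psi_n)$. Then $0\leq F_n\leq\bar\gamma n\|\psi_n\|^2$. By \eqref{ansatz} and Lemma \ref{key} for $(V^+)^*$,
\begin{equation}\label{flux}
\begin{split}
(\eta+\alpha_{n+1})\|\psi_{n+1}\|^2+F_{n+1}&=\Im\big(V^+\chi_0\psi_n\big|G_{n+1}V^+\chi_0\psi_n\big)\\&=F_n+O(\lambda^c).
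\end{split}
\end{equation}
For $n=2$ in Case 2 we use only the first equality. Since $\Im G_3\geq0$, the Schwarz inequality bounds its right side by a multiple of the direct terms. Hence it is $O(1)$.

By \eqref{flux}, $F_{n+1}(1+\frac6{n+1})\leq F_n+O(\lambda^c)$. Therefore $F_{n_0-1}\leq Cn_0^{-6}+o(1)$, with $C$ independent of $n_0$. Using \eqref{flux} again, we get $\|\psi_{n_0}\|^2\leq Cn_0^{-10}+o(1)\leq\alpha_{n_0}^{-9/4}$.

Suppose that $\|\psi_n\|^2\leq\alpha_n^{-9/4}=\alpha_{n+1}^{-3/2}$. If $\alpha_{n+1}\leq\lambda^{-c/2}$, then \eqref{flux} gives
\[
\|\psi_{n+1}\|^2\leq\bar\gamma n\,\alpha_{n+1}^{-5/2}+O(\lambda^c)\alpha_{n+1}^{-1}\leq\alpha_{n+1}^{-9/4}.
\]
Otherwise $K\leq\alpha_{n+1}^{1/4}$, and the same bound follows from Lemma \ref{basic}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
Consider the tame vector
\[
\mathfrak r=(T-E_0-\lambda^2\zeta)\sum_{n=n_*}^{n_1}\psi_n-\lambda^2\psi^{f_1}.
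\]
We call a vector $v$ \emph{removable} if $\|(\hat H-\ii\lambda)^{-1}v\|\leq\lambda^{1+c}$. This holds if $\|v\|\leq K\lambda^2$ and $\|\sh v\|\leq\lambda^{2+c}$. By \eqref{ansatz}, $\mathfrak r$ is the sum of the following terms.
\begin{enumerate}
\item $\lambda V^+(1-\chi_0)\psi_n$ and $\lambda(1-\chi_0)V^-\psi_{n+1}$ for $n<n_1$. They are removable by Lemma \ref{basic}(2),(4).
\item $\lambda^2Q\psi_n$. For the types (b), (c), (d) it is removable for the same reason. For type (a), projections $\sh$ on both sides force $|p|\leq C\lambda^{1/2}$, so the kernel is small.
\item $\lambda V^-\psi_{n_*}$. It vanishes in Case 1. In Case 2 it is $O(\lambda^3)$, since $\fd=O(\lambda^2)$.
\item $\lambda^2\big(\dd\Gamma(\Sigma_1-\Sigma^\delta)-\chi_0V^-G_{n+1}V^+\chi_0\big)\psi_n$ for $n_*<n<n_1$. It is removable by Lemma \ref{key}.
\item $\big(\lambda V^++\lambda^2\dd\Gamma(\Sigma_1-\Sigma^\delta)\big)\psi_{n_1}$. It is $O(K\lambda^{17/8})$ by Lemma \ref{decay}.
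\item $\ii\lambda^2\sum_n\alpha_n\psi_n$. Its norm is at most $C\lambda^2n_0^{-1/2}$ by Lemma \ref{decay}.
\item $\lambda^2\big(\rho\hat H+\dd\Gamma(\Sigma_1)-\chi_0V^-G_{n_*+1}V^+-\zeta\big)\psi^f-\lambda^2\psi^{f_1}$.
\end{enumerate}
In (7) we replace $\chi_0$ by $\sh$, which changes it by a removable vector. In Case 1 we have $\hat H\psi^f=0$, and we use Lemma \ref{key}. In Case 2 we have $\rho\hat H\to\xi\cdot\nabla e$ and $\dd\Gamma(\Sigma_1)\psi^f\to0$, and we use Lemma \ref{two}. In both cases the norm is then $\lambda^2(\|(\cA-\zeta)f-f_1\|+o(1))$.

Thus, for large $n_0$, $\mathfrak r$ is the sum of a removable vector and a vector of norm at most $\lambda^2(\|(\cA-\zeta)f-f_1\|+\epsilon/2)$. Let $c$ be the exponent of the removable part and $\tau=\lambda^{1-c/2}$. Set
\[
\psi'=-(\hat H-\ii\tau)^{-1}\mathfrak r,\qquad\psi=\sum_n\psi_n+\psi' .
\]
Then $\psi'$ is tame and $\|\psi'\|\leq C\lambda^{1+c/2}$. The new remainder is
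\[
\ii\tau\psi'+(T-H_0-\lambda^2\zeta)\psi' .
\]
The first term has norm at most $\lambda^2(\|(\cA-\zeta)f-f_1\|+\epsilon/2)+\lambda^{2+c/2}$. The second is $O(K\lambda^{2+c/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The operator $\cA$ has nonpositive imaginary part, and it is bounded when $\xi$ is bounded. So for a test function $f_1$ we can find a test function $f$ with $\|(\cA-\zeta)f-f_1\|\leq\epsilon$.

Since $e_p$ has summable Fourier coefficients, $E_0$ is an absolutely convergent combination of translations. In this form it acts on Hilbert--Schmidt operators, and it commutes with $\cL$. Theorems \ref{eff} and \ref{quasi} give
\[
\big\|\big(\rho(\cL-E_0)-\zeta\big)J\psi-J\psi^{f_1}\big\|\leq3\epsilon .
\]
The operator $\cL-E_0$ is self-adjoint. By \eqref{iso}, and since $\epsilon$ is arbitrary,
\[
\Lim\big(J\psi^{f_1}\big|\big(\rho(\cL-E_0)-\zeta\big)^{-1}J\psi^{f_1}\big)=\big(f_1\big|(\cA-\zeta)^{-1}f_1\big)
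\]
whenever $\Im\zeta$ is large.

On the left we have Stieltjes transforms of positive measures whose masses tend to $\|f_1\|^2$. On the right we have the Stieltjes transform of a positive measure of the same mass. Convergence on an open set of $\zeta$ therefore implies weak convergence of these measures. Hence their Fourier transforms converge at every $t$. For $t\geq0$ this reads
\[
\Lim\big(J\psi^{f_1}\big|\e^{\ii\rho t(\cL-E_0)}J\psi^{f_1}\big)=\big(f_1\big|\e^{\ii t\cA^*}f_1\big).
\]
Polarization gives both parts of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
By \eqref{phon}, $\nu_p=\sqrt{S_p}(b_p^*+b_{-p})$. By Theorem \ref{eff}, $\cL+e_P$ applied to $L^{-3/2}\sum_pf(p)b_{-p}\Omega$ gives a vector of norm $O(K\lambda)$. Since $e_p$ is bounded below on the support of $f$, the operator $G(\rho(\cL-e_P))$ annihilates this part in the limit. For the part with $b_p^*$ we use the weak convergence that we have just proven.
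\end{proof}

\appendix
\section{Proof of Lemma \ref{alg}}

Write $e_q=F(\varepsilon_q)$, and note that $F'(\varepsilon)^2=(\varepsilon+g)^2/(\varepsilon^2+2g\varepsilon)$. Put
\[
a_q=F'(\varepsilon_q)=\sqrt{1+g^2/e_q^2},\qquad\alpha_q=\frac{g^2}{e_q(e_q^2+g^2)},\qquad v_q=\nabla e_q .
\]
Then $v_{q,j}=2a_q\sin q_j$ is bounded, and
\[
\nabla^2e_q=2a_q\operatorname{diag}(\cos q_j)-\alpha_qv_q\otimes v_q .
\]
Moreover, $a_q>1$, $\ \alpha_q\asymp a_q\asymp1/|q|$, and $|a_q-a_r|\asymp|e_q-e_r|a_qa_r$.

\begin{proof}[Proof of (3)]
If no $\cos q_j$ vanishes, the Hessian is a rank one perturbation of an invertible matrix. If $\cos q_i=0$ and $\cos q_j\neq0$, the principal minor with indices $i,j$ is nonzero. So the rank is at least $2$ outside $\cZ$.

An infinite fiber of $\nabla e$ would contain an arc. On this arc $\varepsilon=\varepsilon_q$ is not constant, because $\varepsilon$ and $v$ determine $\sin q_j$. Thus
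\[
6-\varepsilon=2\sum_j\pm\big(1-v_j^2/(4F'(\varepsilon)^2)\big)^{1/2}
\]
on an interval. Analytic continuation to $\varepsilon\to\infty$ gives a contradiction.
\end{proof}

Up to a sign and a constant, $\Phi=e_q+\varsigma e_r$ with $\varsigma=\sigma_1\sigma_2$. Hence $\nabla\Phi=v_q-\varsigma v_r$ and
\begin{gather}
\nabla^2\Phi=\operatorname{diag}(d_j)-\alpha_qv_q\otimes v_q-\varsigma\alpha_rv_r\otimes v_r,\label{hess}\\
d_j+\ii\partial_j\Phi=2\e^{\ii q_j}\big(a_q+\varsigma a_r\e^{-\ii p_j}\big).\label{diag}
\end{gather}

We first examine the points where $\Phi=0$, $\nabla\Phi=0$ and some $d_j$ vanishes. By \eqref{diag}, $a_q=a_r$ there. For $\varsigma=-$ this contradicts $\Phi=0$. So $\varsigma=+$ and $e_p=2e_q$, and $d_j=0$ exactly when $p_j=\pi$. For the other indices $\nabla\Phi=0$ gives $q_j=r_j$.

Suppose that $p_1=p_2=\pi$. Then $\varepsilon_q=\varepsilon_r$ implies $\varepsilon_q=6-2y$ and $\varepsilon_p=12-4y^2$. Here $y=\cos q_3$ if $p_3\neq\pi$, and $y=0$ otherwise. The equation $e_p=2e_q$ becomes
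\[
(4y-4y^2)(24-4y-4y^2)=2g(12-8y+4y^2).
\]
For $|y|\leq1$ the left side is less than $24$, and the right side is at least $16g$. This is impossible for $g\geq3/2$.

So exactly one index, say $j=1$, has $p_j=\pi$. Then $\varepsilon_q=\varepsilon_r$ gives $\cos q_1=0$, and $\det\nabla^2\Phi=-2\alpha_qv_{q,1}^2d_2d_3\neq0$. We have shown:
\begin{equation}\label{nondeg}
\text{if $\Phi=0$ and $\nabla\Phi=0$, then all $d_j\neq0$ or $\nabla^2\Phi$ is invertible.}
\end{equation}

\begin{proof}[Proof of (1)]
By symmetry we may assume that $a_r\leq a_q$. By \eqref{hess}, the Hessian is a rank one perturbation of $\operatorname{diag}(d_j)$, up to $O(a_r|\nabla\Phi|)$. Hence
\[
s_2(\nabla^2\Phi)\geq2\min_j|a_q+\varsigma a_r\e^{-\ii p_j}|-Ca_r|\nabla\Phi| .
\]
So the claim holds wherever this minimum is at least $c\,\fd\,a_r$.

Let $\varsigma=+$. This condition is satisfied if $|p|\leq1$ or $a_q\geq2a_r$. The remaining $(p,q)$ lie in a compact set on which $p,q,r\neq0$. There the claim follows from \eqref{nondeg}, if $E_*$ is small.

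Let $\varsigma=-$, and fix a small $\epsilon>0$. The condition is satisfied if $|e_q-e_r|\geq\epsilon|p|$. It remains to consider the case $|e_q-e_r|\leq\epsilon|p|$, $|\nabla\Phi|\leq\epsilon|p|$. Write $q=p/2+y$ and $r=p/2-y$, and put $z_j=\sin(p_j/2)$, ordered so that $|z_1|\geq|z_2|\geq|z_3|$. Then
\[
\partial_j\Phi=4a_qz_j\cos y_j+2(a_r-a_q)\sin r_j,\qquad\varepsilon_q-\varepsilon_r=4\sum_jz_j\sin y_j .
\]
The first identity gives $\cos y_1=O(\epsilon)$. Together with $|e_q-e_r|\leq\epsilon|p|$, this keeps $q$ and $r$ away from $0$. The second identity then gives $|z_2|\geq|z_1|/5$. Now \eqref{hess} and \eqref{diag} yield $\nabla^2\Phi=\operatorname{diag}(d_j)+O(\epsilon|p|)$ and $|d_j|\geq c|z_j|-O(\epsilon|p|)$. For small $\epsilon$ we get $s_2\geq c|p|$.
\end{proof}

\begin{proof}[Proof of (2)]
Suppose that the solutions contain an arc. By \eqref{nondeg}, all $d_j\neq0$ on it. Let $\mu=a_q/a_r$. By \eqref{diag},
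\[
\e^{\ii q_j}(\mu+\varsigma\e^{-\ii p_j})=\varrho_j(\mu):=\pm\sqrt{\mu^2+2\varsigma\mu\cos p_j+1},
\]
with fixed signs. Thus $\mu$ determines $q$, so it is not constant on the arc. With $\varrho=\sum_j\varrho_j$ we obtain
\[
\varepsilon_q=6-2\varrho'(\mu),\qquad\varepsilon_r=6-2\varsigma\big(\varrho(\mu)-\mu\varrho'(\mu)\big),\qquad\mu^2F'(\varepsilon_r)^2=F'(\varepsilon_q)^2 .
\]
If $\varrho$ is affine, then $\varepsilon_q$ and $\varepsilon_r$ are constant, and so is $\mu$, which we have excluded. Otherwise $\varrho$ has a branch point $\mu_0=-\varsigma\e^{\ii p_j}\notin\rr$. We continue the three identities analytically to $\mu_0$. There $\varepsilon_q,\varepsilon_r\to\infty$, so the last identity gives $\mu_0^2=1$. This is a contradiction.
\end{proof}

\end{document}
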